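\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Cay}{Cay}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}
\title{Quantum isomorphisms and private information retrieval}
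\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the asymptotic communication complexity of one-round, two-server private information retrieval when the servers share entanglement.
A classical user can read any entry of an $n$-bit database using four classical messages of $\lceil\log_2(n+1)\rceil$ bits each, with no error and with perfect privacy for both the user and the database.
We prove a matching lower bound of $(4-o(1))\log_2 n$ bits.
No classical scheme can be this efficient, and the best one known to us is super-polylogarithmic.
Our scheme is a quantum isomorphism between two strongly regular Cayley graphs, built from a cocycle twist whose commutation relations are the database.
As a second application, we show that with shared entanglement every Boolean function of two $k$-bit inputs has a perfect private simultaneous messages protocol using $4k+2$ classical bits, improving the general bound $O(2^{k/2})$.
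\end{abstract}

\section{Introduction}

Private information retrieval (PIR) allows a user to read the $i$-th entry of a database $D\in\{0,1\}^n$ without revealing $i$ to the servers that store it.
It was introduced by Chor, Goldreich, Kushilevitz and Sudan \cite{CGKS}.
They showed that unconditional privacy costs $n$ bits of communication with one server, but only $O(n^{1/3})$ bits with two servers that hold the same database and do not talk to each other.
This exponent stood for two decades, until Dvir and Gopi \cite{DG} reached $n^{O(\sqrt{\log\log n/\log n})}$ by building on the codes of Yekhanin and Efremenko \cite{Yek, Efr}.
The known lower bounds are only logarithmic; Wehner and de Wolf proved that $(5-o(1))\log n$ bits are needed \cite{WW}.
Locating the cost of two-server PIR within this range is a long-standing problem, closely tied to the theory of locally decodable codes \cite{KT}.

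Quantum resources have been brought to this problem in several ways.
Kerenidis and de Wolf gave a two-server scheme with $O(n^{3/10})$ qubits of communication \cite{KW}.
A single server entangled with the user can achieve logarithmic communication under a weakened notion of privacy \cite{KLLR, ABC}, while full privacy against a single server still has linear cost \cite{Nay, BB}.
Song and Hayashi considered servers that are \emph{entangled with each other}, and found the optimal download rate for long records, using queries of length linear in the number of records \cite{SH}.
Such entanglement does not weaken the privacy guarantee, since it does not let the servers communicate.
To our knowledge, no two-server scheme with polylogarithmic communication was known, with or without entanglement.

Our approach is related to quantum isomorphisms of graphs \cite{AMR, MRV}.
Bravo Hern\'andez, Hern\'andez Palomares and Viales Sol\'is \cite{BHV}, following Musto, Reutter and Verdon \cite{MRV} and Gromada \cite{Gro}, deform a strongly regular Cayley graph by twisting a group algebra with a $2$-cocycle.
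The deformed graph is joined to the original by an explicit finite-dimensional quantum isomorphism.
For instance, their quantum Clebsch graph is obtained by making the four generators of $\bbZ_2^4$ anticommute.

\smallskip

In this paper we {\bf take the database as the cocycle}.
We introduce one generator for each possible query, and let two generators commute or anticommute according to an entry of $D$.
The resulting quantum isomorphism is the strategy of the two servers, and it settles the problem in the entangled setting.
As in \cite{WW}, we consider one-round schemes with two queries of $t$ bits and two answers of $s$ bits, whose communication is $2t+2s$.
Logarithms are in base $2$.

\begin{thmalpha}\label{thmalpha:PIR}{\bf [Theorem \ref{thm:PIR}]}
The communication complexity of one-round PIR with two entangled servers is $(4+o(1))\log n$. More precisely:
\begin{enumerate}[label={\bf (A\arabic*)}]
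\item {\bf Upper bound:} There is a scheme with a classical user in which each query and each answer consists of $\lceil\log(n+1)\rceil$ classical bits.
It never errs, neither server learns anything about $i$, and even a dishonest user learns at most one entry of $D$.
The servers share $O(n)$ EPR pairs.
\item {\bf Lower bound:} For fixed $\varepsilon>0$, every scheme with success probability at least $1/2+\varepsilon$ communicates at least $4\log n-O(\log\log n)$ bits, regardless of the amount of entanglement.
\end{enumerate}
\end{thmalpha}

The upper bound lies {\bf below the classical lower bound} of \cite{WW}, so no classical scheme can match it.
The EPR pairs are shared only between the servers and do not depend on $D$ or $i$.
They are consumed by the retrieval and, as usual, are not counted as communication.
Theorem \ref{thmalpha:PIR} does not settle the problem for unentangled servers.

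The structure behind the scheme is the following.
Let $V=\bbF_2^m$, and for a function $c:V\to\bbF_2$ with $c(0)=0$ consider the strongly regular graph
\begin{equation}\label{eqn:Gc}
\cG_c:=\Cay\big(V\times V,\ \{(u,z)\mid u\cdot z+c(u)=1\}\big).
\end{equation}

\begin{thmalpha}\label{thmalpha:Twist}{\bf [Theorem \ref{thm:Twist}]}
For every such $c$ there are projective measurements $\{P_{x,w}\}_{w\in V}$ on $m+2^m$ qubits, one for each $x\in V$, with the following properties:
\begin{enumerate}[label={\bf (B\arabic*)}]
\item {\bf Exchange relation:} $P_{x,w}P_{y,w'}=0$ unless $(x+y)\cdot(w+w')=c(x+y)$.
\item {\bf Uniformity:} For $x\neq y$, the normalized trace of $P_{x,w}P_{y,w'}$ equals $2/4^m$ whenever $(x+y)\cdot(w+w')=c(x+y)$.
\item {\bf Quantum isomorphism:} The $P_{x,w}$ are the nonzero entries of a quantum isomorphism $\cG_0\cong_q\cG_c$.
\end{enumerate}
\end{thmalpha}

The idea of the proof is short.
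The twist provides unitaries $\gamma_u$ with $\gamma_u\gamma_v=(-1)^{c(u+v)}\gamma_v\gamma_u$.
The servers share a uniform superposition of shifts $\tau\in V$, and on queries $x$ and $y$ they apply $\gamma_{\tau+x}$ and $\gamma_{\tau+y}$ to the two halves of a maximally entangled state.
Replacing $\tau$ by $\tau+x+y$ exchanges these two operators.
The two branches therefore interfere with sign $(-1)^{c(x+y)}$, and this sign is visible after measuring the short register $\tau$ alone.

Encoding a function value as a commutator on a large register is not new.
It appears in Potechin's amortized branching programs \cite{Pot}, and Gu\'erin, Feix, Ara\'ujo and Brukner \cite{GFAB} read off a commutation sign by sending a register between two parties in a superposition of both orders.
What the shift $\tau$ adds is that the two orders interfere without any register travelling between the parties.

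Our second application concerns {\bf private simultaneous messages} (PSM), the model of secure computation of Feige, Kilian and Naor \cite{FKN}.
Two players with $k$-bit inputs $x$ and $y$ each send one message to a referee, who must learn $f(x,y)$ and nothing else.
Beimel, Ishai, Kumaresan and Kushilevitz showed that $O(2^{k/2})$ bits suffice for every $f$ \cite{BIKK}.
Quantum versions were introduced by Kawachi and Nishimura \cite{KN} and studied further in \cite{GMPY, Nis}, but we know of no earlier subexponential bound valid for all functions, even with quantum messages and unlimited entanglement.

\begin{thmalpha}\label{thmalpha:PSM}{\bf [Theorem \ref{thm:PSM}]}
Every $f:\{0,1\}^k\times\{0,1\}^k\to\{0,1\}$ has a perfectly correct and perfectly private PSM protocol in which two entangled players each send $2k+1$ classical bits.
Consequently, the worst-case communication cost of PSM with entanglement is $\Theta(k)$.
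\end{thmalpha}

For the weaker task of conditional disclosure of secrets, it was recently shown that polynomially long quantum messages and polynomial shared randomness suffice for all functions; see May's exposition \cite{May}.
That result is incomparable with Theorem \ref{thmalpha:PSM}, which uses $O(4^k)$ EPR pairs.

We record two further consequences of the construction.

\begin{coralpha}\label{coralpha:More}
{\bf [Propositions \ref{prop:LessEntanglement} and \ref{prop:Addressing}]}
\begin{enumerate}[label={\bf (D\arabic*)}]
\item {\bf Sublinear entanglement:} For each fixed $\delta>0$, there is an errorless two-server PIR scheme with $O(\log n)$ communication and $O(n^{1/2+\delta})$ EPR pairs.
\item {\bf Addressing:} The generalized addressing function of \cite{BGKL} over $\bbF_2^m$ has an errorless simultaneous protocol with $2m+1$ classical bits if the two speakers are entangled.
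Without entanglement it requires $\Omega(2^{m/2})$ qubits.
\end{enumerate}
\end{coralpha}

\tableofcontents

\section{Preliminaries}

All Hilbert spaces are finite-dimensional.
We write $A^\dag$ for the adjoint, $A^\top$ for the transpose in the standard basis, and $\tr$ for the normalized trace.
A {\bf projective measurement} is a family of orthogonal projections summing to the identity.
The {\bf maximally entangled state} $\Phi_H=\dim(H)^{-1/2}\sum_j e_j\otimes e_j\in H\otimes H$ satisfies
\begin{equation}\label{eqn:MaxEnt}
\langle\Phi_H,(A\otimes B^\top)\Phi_H\rangle=\tr(AB).
\end{equation}
If $H$ consists of $\ell$ qubits, then $\Phi_H$ consists of $\ell$ {\bf EPR pairs}.
Measuring both halves of an EPR pair in the standard basis gives a shared uniform bit.

\begin{defn}[c.f. \cite{AMR}]\label{defn:QIso}
A {\bf quantum isomorphism} $\cG\cong_q\cG'$ between finite graphs is a matrix of projections $\mathbf{u}_{p,p'}$ on a nonzero Hilbert space, indexed by the vertices $p$ of $\cG$ and $p'$ of $\cG'$, with two properties.
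Every row and every column sums to the identity, and $\mathbf{u}_{p,p'}\mathbf{u}_{q,q'}=0$ whenever exactly one of $pq$ and $p'q'$ is an edge.
\end{defn}

Throughout, $V=\bbF_2^m$ with $m\geq1$ carries the standard dot product and an arbitrary total order, and $N:=2^m$.

\begin{defn}\label{defn:Twisted}
Let $c:V\to\bbF_2$ satisfy $c(0)=0$.
A {\bf $c$-twisted family} on a Hilbert space $K$ is a collection of self-adjoint unitaries $\{\gamma_u\}_{u\in V}$ such that
\begin{equation}\label{eqn:Commutation}
\gamma_u\gamma_v=(-1)^{c(u+v)}\gamma_v\gamma_u\qquad\forall u,v\in V.
\end{equation}
\end{defn}

Such a family is a $*$-representation of a twisted group algebra $\bbC^{\sigma}[\bbZ_2^{V}]$.
Here $\sigma$ is the bicharacter whose value on a pair of standard generators $(\epsilon_u,\epsilon_v)$ is $(-1)^{c(u+v)}$ if $u>v$, and $1$ otherwise.
When $m=2$ and $c(u)=1$ for all $u\neq0$, this is the Clifford algebra on which the quantum Clebsch graph of \cite[\S6.1]{BHV} is defined.

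\begin{ex}[{\bf The standard family}]\label{ex:Standard}
Let $K=(\bbC^2)^{\otimes V}$, and let $X_u$ and $Z_u$ be the Pauli matrices acting on the qubit labelled by $u$.
As in the Jordan--Wigner transformation, put
$$
\gamma_u:=X_u\prod_{v<u}Z_v^{\,c(u+v)}.
$$
These are real symmetric unitaries.
For $v<u$, the only qubit on which the tensor factors of $\gamma_u$ and $\gamma_v$ can fail to commute is $v$, where they are $Z^{c(u+v)}$ and $X$.
Thus Equation (\ref{eqn:Commutation}) holds.

For $u\neq v$, the product $\gamma_u\gamma_v$ equals $X_uX_v$ times a diagonal unitary.
Products belonging to different two-element sets $\{u,v\}$ flip different sets of qubits, and are therefore {\bf orthonormal} for the inner product $\tr(A^\dag B)$.
\end{ex}

We now fix the model of retrieval.

\begin{defn}\label{defn:PIR}
An {\bf entangled two-server PIR scheme} with parameters $(n,t,s,\varepsilon)$, where $0<\varepsilon\leq1/2$, runs as follows.
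The servers share a fixed bipartite state, and both hold $D\in\{0,1\}^n$.
The user holds $i\in\{1,\dots,n\}$, tosses private coins, and sends a query $x\in\{0,1\}^t$ to the first server and a query $y\in\{0,1\}^t$ to the second.
Each server measures its part of the state with a POVM depending on $D$ and its own query, and returns the outcome, which lies in $\{0,1\}^s$.
From $i$, the coins and the two answers, the user computes an output bit.
We require:
\begin{enumerate}[label={\bf (PIR\arabic*)},leftmargin=*]
\item\label{item:Correct} {\bf Correctness:} For all $D$ and $i$, the output equals $D_i$ with probability at least $1/2+\varepsilon$.
\item\label{item:Private} {\bf User privacy:} The two marginals $\mu$ and $\nu$ of the distribution $\pi_i$ of $(x,y)$ do not depend on $i$.
\end{enumerate}
The {\bf communication} of the scheme is $2t+2s$.
We call the scheme {\bf symmetric} (c.f. \cite{GIKM}) if it also satisfies:
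\begin{enumerate}[label={\bf (PIR\arabic*)},leftmargin=*,start=3]
\item\label{item:Symmetric} {\bf Database privacy:} For every pair $(x,y)$ there is an index $j$ such that the joint distribution of the two answers depends on $D$ only through $D_j$.
\end{enumerate}
\end{defn}

Condition \ref{item:Private} protects the user against servers that deviate arbitrarily from the protocol, provided they do not communicate.
Indeed, whatever state they prepare in advance, the local operations of one server do not change the reduced state of the other.
The view of a server is thus its initial reduced state together with an independent query whose distribution does not depend on $i$.

Our lower bounds use two standard tools.
The first is the bound for random access codes.

\begin{lem}[c.f. \cite{Nay}]\label{lem:RAC}
Let $D$ be uniform in $\{0,1\}^n$, and let $W$ be a possibly randomized encoding of $D$ into $\ell$ bits or qubits.
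Let $(1+\beta_i)/2$ be the optimal probability of guessing $D_i$ from $W$.
Then $\sum_i\beta_i^2\leq2\ell$.
\end{lem}
\begin{proof}
Let $h$ be the binary entropy.
Data processing and Fano's inequality give $I(D_i;W)\geq1-h((1+\beta_i)/2)\geq\beta_i^2/2$.
Since the $D_i$ are independent, the chain rule gives $\sum_iI(D_i;W)\leq I(D;W)$.
As $D$ is classical, this is at most the entropy of $W$, hence at most $\ell$.
\end{proof}

The second is the matrix Khintchine inequality.

\begin{thm}[{\cite[Theorem 4.1.1]{Tro}}]\label{thm:Khintchine}
Let $B_1,\dots,B_n$ be $d_1\times d_2$ matrices with $\|\sum_iB_iB_i^\dag\|\leq v$ and $\|\sum_iB_i^\dag B_i\|\leq v$ in operator norm.
For $D$ uniform in $\{0,1\}^n$,
$$
\bbE\,\Big\|\sum_i(-1)^{D_i}B_i\Big\|\leq\sqrt{2v\ln(d_1+d_2)}.
$$
\end{thm}

\section{Deforming Cayley graphs by Boolean functions}\label{sec:Twist}

In this section we fix $c:V\to\bbF_2$ with $c(0)=0$.
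The function $u\cdot z+c(u)$ in Equation (\ref{eqn:Gc}) is a bent function of Maiorana--McFarland type, since
$$
\sum_{u,z\in V}(-1)^{u\cdot z+c(u)+a\cdot u+b\cdot z}=N(-1)^{c(b)+a\cdot b}\qquad\forall a,b\in V.
$$
So $\cG_c$ has degree $(N^2-N)/2$, its remaining eigenvalues are $\pm N/2$, and it is strongly regular with parameters independent of $c$.
We shall show that it is a deformation of $\cG_0$.

\begin{construction}[{\bf Measurements from a twisted family}]\label{const:Measurements}
Let $\{\gamma_u\}_{u\in V}$ be a $c$-twisted family on $K$, and let $H:=\ell^2(V)\otimes K$.
For $x,w\in V$, define a self-adjoint unitary on $H$ and a Fourier basis vector of $\ell^2(V)$ by
$$
U_x:=\sum_{\tau\in V}|\tau\rangle\langle\tau|\otimes\gamma_{\tau+x}
\qquad\text{and}\qquad
|\chi_w\rangle:=\frac{1}{\sqrt N}\sum_{\tau\in V}(-1)^{w\cdot\tau}|\tau\rangle.
$$
Consider the isometry $E_{x,w}:=U_x(|\chi_w\rangle\otimes\id_K):K\to H$ and its range projection
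\begin{equation}\label{eqn:P}
P_{x,w}:=E_{x,w}E_{x,w}^\dag=U_x\big(|\chi_w\rangle\langle\chi_w|\otimes\id_K\big)U_x.
\end{equation}
Since the $|\chi_w\rangle$ form an orthonormal basis, $\{P_{x,w}\}_{w\in V}$ is a projective measurement for each $x$.
It is performed by applying $U_x$ and then measuring the $m$ qubits of $\ell^2(V)$ in the Hadamard basis.
\end{construction}

Correctness of all our protocols rests on the next lemma.

\begin{lem}[{\bf Exchange relation}]\label{lem:Exchange}
With the notation of Construction \ref{const:Measurements}, $P_{x,w}P_{y,w'}=0$ unless
\begin{equation}\label{eqn:Exchange}
(x+y)\cdot(w+w')=c(x+y).
\end{equation}
\end{lem}
\begin{proof}
We have $P_{x,w}P_{y,w'}=E_{x,w}\,A\,E_{y,w'}^\dag$, where
\begin{equation}\label{eqn:Overlap}
A:=E_{x,w}^\dag E_{y,w'}=\frac1N\sum_{\tau\in V}A_\tau,
\qquad
A_\tau:=(-1)^{(w+w')\cdot\tau}\,\gamma_{\tau+x}\gamma_{\tau+y}.
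\end{equation}
Put $u=x+y$.
In characteristic two, $\tau+u+x=\tau+y$ and $\tau+u+y=\tau+x$.
Moreover $(\tau+x)+(\tau+y)=u$, so Equation (\ref{eqn:Commutation}) gives
\begin{equation}\label{eqn:Swap}
A_{\tau+u}=(-1)^{(w+w')\cdot(\tau+u)}\,\gamma_{\tau+y}\gamma_{\tau+x}=(-1)^{(w+w')\cdot u+c(u)}A_\tau.
\end{equation}
Summing over $\tau$ yields $A=(-1)^{(w+w')\cdot u+c(u)}A$.
Hence $A=0$ when Equation (\ref{eqn:Exchange}) fails.
\end{proof}

For the standard family, the outcomes carry no information beyond Equation (\ref{eqn:Exchange}).

\begin{prop}\label{prop:Uniform}
Apply Construction \ref{const:Measurements} to the family of Example \ref{ex:Standard}.
If $x\neq y$ and Equation (\ref{eqn:Exchange}) holds, then
$$
\tr(P_{x,w}P_{y,w'})=2/N^2.
$$
If $x=y$, then $\tr(P_{x,w}P_{y,w'})=\delta_{w,w'}/N$.
\end{prop}
\begin{proof}
Keep the notation of Equation (\ref{eqn:Overlap}).
Since $\dim H=N\dim K$, we have $\tr(P_{x,w}P_{y,w'})=\tr(A^\dag A)/N$.
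If $x=y$, then $A=\delta_{w,w'}\id_K$, which proves the second claim.

Suppose that $u=x+y\neq0$ and that Equation (\ref{eqn:Exchange}) holds.
Then $A_{\tau+u}=A_\tau$ by Equation (\ref{eqn:Swap}).
Hence $A=\frac2N\sum_\tau A_\tau$, where $\tau$ now runs over representatives of the $N/2$ cosets of $\{0,u\}$.
Different representatives give different sets $\{\tau+x,\tau+y\}$, so the corresponding $A_\tau$ are orthonormal by Example \ref{ex:Standard}.
Therefore $\tr(A^\dag A)=\frac{4}{N^2}\cdot\frac N2=\frac2N$.
\end{proof}

We can now assemble the main result of this section.

\begin{thm}\label{thm:Twist}{\bf [Theorem \ref{thmalpha:Twist}]}
Let $c:\bbF_2^m\to\bbF_2$ satisfy $c(0)=0$.
The measurements $\{P_{x,w}\}_{w\in V}$ obtained from the standard $c$-twisted family act on $m+2^m$ qubits and satisfy:
\begin{enumerate}[label={\bf (B\arabic*)}]
\item\label{item:Exchange} $P_{x,w}P_{y,w'}=0$ unless Equation (\ref{eqn:Exchange}) holds.
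\item\label{item:Uniform} If $x\neq y$ and Equation (\ref{eqn:Exchange}) holds, then $\tr(P_{x,w}P_{y,w'})=2/4^m$.
\item\label{item:QIso} The projections $\mathbf{u}_{(x,z),(x',z')}:=\delta_{x,x'}P_{x,z+z'}$ form a quantum isomorphism $\cG_0\cong_q\cG_c$.
\end{enumerate}
\end{thm}
\begin{proof}
Items \ref{item:Exchange} and \ref{item:Uniform} are Lemma \ref{lem:Exchange} and Proposition \ref{prop:Uniform}.

\smallskip

\ref{item:QIso}: The nonzero entries of any row or column of $\mathbf{u}$ form one of the measurements $\{P_{x,w}\}_w$, so they sum to the identity.
Suppose that $\mathbf{u}_{(x,z),(x',z')}\mathbf{u}_{(y,r),(y',r')}\neq0$.
Then $x'=x$ and $y'=y$, and \ref{item:Exchange} with $w=z+z'$ and $w'=r+r'$ gives
$$
(x+y)\cdot(z+r)=(x+y)\cdot(z'+r')+c(x+y).
$$
The left side is $1$ exactly when $(x,z)\sim(y,r)$ in $\cG_0$.
The right side is $1$ exactly when $(x,z')\sim(y,r')$ in $\cG_c$.
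\end{proof}

In the examples of \cite{BHV}, the twisted group acts on the graph by translations and the deformed vertex set is noncommutative.
Here the twisted group has one generator for each point of $V$, and the deformed graph is again classical.
The larger group is what allows the cocycle to hold $2^m-1$ arbitrary bits while a vertex is named by only $2m$ bits.

\begin{remark}\label{rem:NotClassical}
Equation (\ref{eqn:Exchange}) cannot in general be satisfied without entanglement.
If $w=w(x)$ and $w'=w'(y)$ are functions, then the matrix
$$
\big[x\cdot w(x)+y\cdot w(x)+x\cdot w'(y)+y\cdot w'(y)\big]_{x,y\in V}
$$
has rank at most $2m+2$ over $\bbF_2$.
If $c(u)=1$ for all $u\neq0$, then the matrix $[c(x+y)]_{x,y}$ squares to the identity and has rank $2^m$, which is larger once $m\geq4$.
Shared randomness does not help, because it can be fixed.
\end{remark}

\section{Lower bounds for entangled servers}\label{sec:Lower}

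Throughout this section we fix a scheme with parameters $(n,t,s,\varepsilon)$, and use the notation $\pi_i,\mu,\nu$ of Definition \ref{defn:PIR}.
Classical lower bounds view the list of answers to all possible queries as a locally decodable code \cite{KT, KW, WW}.
Entangled servers have no such list, since their measurements for different queries need not commute.
We therefore bound $t$ and $s$ directly, beginning with a version of the information argument of \cite{KT} that looks at one pair of queries at a time.

\begin{prop}[{\bf Length of the queries}]\label{prop:Queries}
We have $\varepsilon^2n\leq s\,2^t$.
\end{prop}
\begin{proof}
Let $D$ be uniform.
For fixed queries $(x,y)$, let $(1+\beta_i(x,y))/2$ be the optimal probability of guessing $D_i$ from the two answers.
The answers have $2s$ bits in total, so Lemma \ref{lem:RAC} gives $\sum_i\beta_i(x,y)^2\leq4s$.

Conditioned on $(x,y)$, the user's coins are independent of the database and the answers.
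Hence \ref{item:Correct} implies $\sum_{x,y}\pi_i(x,y)\beta_i(x,y)\geq2\varepsilon$ for each $i$.
By convexity, $\sum_{x,y}\pi_i(x,y)\beta_i(x,y)^2\geq4\varepsilon^2$.
Now sum over $i$ and use $\pi_i(x,y)\leq\mu(x)$, which holds by \ref{item:Private}:
$$
4\varepsilon^2n\leq\sum_{x,y}\mu(x)\sum_i\beta_i(x,y)^2\leq4s\,2^t.
$$
This is the claimed inequality.
\end{proof}

For the answers we use matrix concentration, in the spirit of \cite{KW, BRW}.
For classical schemes with arbitrary decoders, \cite{WW} proves an inequality of the following type with $4^s$ in place of $2^s$.
To match our construction we need $2^s$.
We obtain it from a rescaling that exploits the orthogonality of different answers to the same query.

\begin{prop}[{\bf Length of the answers}]\label{prop:Answers}
We have $\varepsilon^2n\leq2(t+s+1)\,2^s$.
\end{prop}
\begin{proof}
Discard all queries with $\mu(x)=0$ or $\nu(y)=0$.

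\smallskip

\emph{The user's matrices.}
For $\pi_i(x,y)>0$, define a $2^s\times2^s$ matrix $G_{ixy}$ as follows.
Its $(w,w')$ entry is the mean of $(-1)^{\text{output}}$ on index $i$ and answers $(w,w')$, over the user's coins conditioned on the queries being $(x,y)$.
Put $G_{ixy}=0$ if $\pi_i(x,y)=0$.
All entries lie in $[-1,1]$ and do not depend on $D$.
Define a block matrix $M_i$ and block diagonal matrices $S_i$ and $S_i'$ by
$$
(M_i)_{xy}:=\frac{\pi_i(x,y)}{\sqrt{\mu(x)\nu(y)}}\,G_{ixy},
$$
$$
(S_i)_{xx}:=\sum_y\frac{\pi_i(x,y)}{\mu(x)}\,G_{ixy}G_{ixy}^\dag,
\qquad
(S_i')_{yy}:=\sum_x\frac{\pi_i(x,y)}{\nu(y)}\,G_{ixy}^\dag G_{ixy}.
$$
By \ref{item:Private}, both sums are convex combinations.
So $S_i$ and $S_i'$ are positive semidefinite, and their diagonal entries are at most $2^s$.
For any block vector $\zeta=(\zeta_x)_x$, convexity of the squared norm gives
$$
\|M_i^\dag\zeta\|^2
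=\sum_y\nu(y)\Big\|\sum_x\frac{\pi_i(x,y)}{\nu(y)}\cdot\frac{G_{ixy}^\dag\zeta_x}{\sqrt{\mu(x)}}\Big\|^2
\leq\sum_{x,y}\frac{\pi_i(x,y)}{\mu(x)}\|G_{ixy}^\dag\zeta_x\|^2
=\langle\zeta,S_i\zeta\rangle.
$$
Thus $M_iM_i^\dag\leq S_i$, and in the same way $M_i^\dag M_i\leq S_i'$.

\smallskip

\emph{Rescaling.}
Let $\lambda:=n2^s$ and put
$$
R:=\lambda\id+\sum_iS_i,\qquad R':=\lambda\id+\sum_iS_i',\qquad B_i:=R^{-1/2}M_i(R')^{-1/2}.
$$
The matrices $R$ and $R'$ are block diagonal, with diagonal entries at most $2\lambda$.
Since $(R')^{-1}\leq\lambda^{-1}\id$, we get
$$
\sum_iB_iB_i^\dag\leq\lambda^{-1}R^{-1/2}\Big(\sum_iS_i\Big)R^{-1/2}\leq\lambda^{-1}\id,
$$
and likewise $\sum_iB_i^\dag B_i\leq\lambda^{-1}\id$.
Each $B_i$ has at most $2^{t+s}$ rows and at most $2^{t+s}$ columns.
Writing $B_D:=\sum_i(-1)^{D_i}B_i$, Theorem \ref{thm:Khintchine} gives
\begin{equation}\label{eqn:NormBound}
\bbE\|B_D\|\leq\sqrt{2(t+s+1)/\lambda}.
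\end{equation}

\smallskip

\emph{The servers' vectors.}
Fix $D$.
By purification and Naimark dilation, we may assume that the servers share a unit vector $\psi$ and use projective measurements $\{Q_{x,w}\}_w$ and $\{Q'_{y,w'}\}_{w'}$.
Let $\xi$ and $\eta$ be the vectors with Hilbert space valued entries
$$
\xi_{x,w}:=\sqrt{\mu(x)}\,(Q_{x,w}\otimes\id)\psi
\qquad\text{and}\qquad
\eta_{y,w'}:=\sqrt{\nu(y)}\,(\id\otimes Q'_{y,w'})\psi.
$$
Then $\langle\xi,(M_i\otimes\id)\eta\rangle$ is the expectation of $(-1)^{\text{output}}$ on index $i$ and database $D$.
So \ref{item:Correct} gives $(-1)^{D_i}\langle\xi,(M_i\otimes\id)\eta\rangle\geq2\varepsilon$ for every $i$.

For fixed $x$, the vectors $\xi_{x,w}$ are pairwise orthogonal.
As $R$ is block diagonal, only its diagonal entries contribute to
$$
\|(R^{1/2}\otimes\id)\xi\|^2=\sum_{x,w}R_{(x,w),(x,w)}\|\xi_{x,w}\|^2\leq2\lambda.
$$
The same bound holds for $R'$ and $\eta$.
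Summing over $i$, we obtain
$$
2\varepsilon n\leq\big\langle(R^{1/2}\otimes\id)\xi,\ (B_D\otimes\id)\big((R')^{1/2}\otimes\id\big)\eta\big\rangle\leq2\lambda\|B_D\|.
$$
This holds for every $D$.
Averaging and using Equation (\ref{eqn:NormBound}) gives $\varepsilon^2n^2\leq2\lambda(t+s+1)$, and substituting $\lambda=n2^s$ finishes the proof.
\end{proof}

\section{Applications}\label{sec:Applications}

All protocols in this section use Construction \ref{const:Measurements} in the same way.
Two parties who know $c$ share $\Phi_H$.
The first holds $x\in V$ and measures $\{P_{x,w}\}_w$, while the second holds $y\in V$ and measures $\{P_{y,w'}^\top\}_{w'}$.
We say that they {\bf run the $c$-twist on $(x,y)$}, and unless stated otherwise they use the standard family.
By Equation (\ref{eqn:MaxEnt}), they obtain the outcomes $(w,w')$ with probability $\tr(P_{x,w}P_{y,w'})$.
By Lemma \ref{lem:Exchange}, these outcomes always satisfy Equation (\ref{eqn:Exchange}).

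\subsection{Private information retrieval}

\begin{construction}[{\bf A logarithmic two-server scheme}]\label{const:PIR}
Let $m=\lceil\log(n+1)\rceil$, and fix distinct nonzero vectors $u_1,\dots,u_n\in V$.
For a database $D$, let $c_D(u_i):=D_i$ and let $c_D$ vanish at all other points.
The servers share $m+2^m$ EPR pairs.
To retrieve $D_i$:
\begin{enumerate}
\item The user picks $x\in V$ uniformly, sends $x$ to the first server, and sends $y:=x+u_i$ to the second.
\item The servers run the $c_D$-twist on $(x,y)$ and return their outcomes $w$ and $w'$.
\item The user outputs $u_i\cdot(w+w')$.
\end{enumerate}
\end{construction}

\begin{thm}\label{thm:PIR}{\bf [Theorem \ref{thmalpha:PIR}]}
Let $n\geq1$.
\begin{enumerate}[label={\bf (A\arabic*)}]
\item\label{item:Upper} Construction \ref{const:PIR} is a symmetric entangled two-server PIR scheme with $t=s=\lceil\log(n+1)\rceil$ and success probability $1$.
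It uses at most $2n+\lceil\log(n+1)\rceil$ EPR pairs.
\item\label{item:Lower} Every entangled two-server PIR scheme with parameters $(n,t,s,\varepsilon)$ satisfies
$$
2t+2s\geq4\log n-4\log(2\log n+1)-8\log(1/\varepsilon)-2.
$$
\end{enumerate}
\end{thm}
\begin{proof}
\ref{item:Upper}: Since $x+y=u_i$, Equation (\ref{eqn:Exchange}) says that the output is $c_D(u_i)=D_i$.
Each of $x$ and $x+u_i$ is uniform on $V$, which gives \ref{item:Private}.

For \ref{item:Symmetric}, let $(x,y)$ be any pair of queries and apply Proposition \ref{prop:Uniform}.
If $x=y$, then the two answers are equal and uniform, whatever $D$ is.
If $x\neq y$, then they are uniform among the solutions of Equation (\ref{eqn:Exchange}).
This distribution depends only on $c_D(x+y)$, which is either one fixed entry of $D$ or identically zero.
Finally, $2^{m-1}\leq n$ gives the bound on the number of EPR pairs.

\smallskip

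\ref{item:Lower}: We may assume that $t+s\leq2\log n$, as otherwise there is nothing to prove.
Multiplying the inequalities of Propositions \ref{prop:Queries} and \ref{prop:Answers} gives
$$
\varepsilon^4n^2\leq2s(t+s+1)\,2^{t+s}\leq2(2\log n+1)^2\,2^{t+s}.
$$
Taking logarithms and doubling proves the claim.
\end{proof}

\begin{remark}
The constant $4$ refers to the convention that both servers use the same message lengths.
If the four lengths are allowed to differ, we can pad the shorter query and the shorter answer.
Item \ref{item:Lower} then shows that the original total is at least $(2-o(1))\log n$, so the complexity is still $\Theta(\log n)$.
\end{remark}

The entanglement needed is governed by the rank of the commutation form.
It can be reduced by encoding the database as a polynomial of low degree, using the splitting of monomials familiar from \cite{BGKL, CLP}.
We do not claim database privacy for this variant.

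\begin{prop}\label{prop:LessEntanglement}
For each fixed $\delta>0$, there are entangled two-server PIR schemes with success probability $1$ and communication $O(\log n)$ that use $O(n^{1/2+\delta})$ EPR pairs.
\end{prop}
\begin{proof}
Let $n\geq2$, and fix an integer $\kappa$ with $\kappa^{2\delta}\geq2e$.
Let $d$ be the least even integer with $\kappa^d\geq n$, and put $m=\kappa d=O(\log n)$.
Since $\binom md\geq\kappa^d$, there are distinct vectors $u_1,\dots,u_n\in V$ of Hamming weight $d$.
Define
$$
c(v):=\sum_{i=1}^nD_i\prod_{j\in\operatorname{supp}(u_i)}v_j.
$$
Then $c(0)=0$ and $c(u_i)=D_i$.

Every monomial of $c(u+v)$ has degree at most $d/2$ in $u$ or degree at most $d/2$ in $v$.
Grouping the monomials by this low-degree factor shows that the matrix $[c(u+v)]_{u,v}$ has rank at most $2\rho$ over $\bbF_2$, where
$$
\rho:=\sum_{j\leq d/2}\binom mj\leq(2e\kappa)^{d/2}\leq(\kappa^d)^{1/2+\delta}\leq(\kappa^2n)^{1/2+\delta}.
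$$
This matrix is symmetric with zero diagonal.
By the normal form for alternating forms, there are maps $a,b:V\to\bbF_2^\rho$ with
$$
c(u+v)=a(u)\cdot b(v)+a(v)\cdot b(u).
$$
Let $\gamma_u$ be the Pauli operator $X^{a(u)}Z^{b(u)}$ on $\rho$ qubits, multiplied by $\sqrt{-1}$ if $a(u)\cdot b(u)=1$.
These operators form a $c$-twisted family.
Now follow the three steps of Construction \ref{const:PIR} with these $u_i$ and this family, using $m+\rho$ EPR pairs.
Correctness follows from Lemma \ref{lem:Exchange}, and each query is again uniform.
\end{proof}

\subsection{Simultaneous messages}

\begin{defn}[c.f. \cite{FKN, KN}]\label{defn:PSM}
In an {\bf entangled PSM protocol} for $f:\bbF_2^k\times\bbF_2^k\to\bbF_2$, Alice and Bob share a fixed state and receive $x$ and $y$, respectively.
Each performs a local measurement and sends one classical message to a referee, who has no access to the inputs or to the shared state.
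The protocol is {\bf perfect} if the referee always outputs $f(x,y)$, and the joint distribution of the two messages depends on $(x,y)$ only through $f(x,y)$.
\end{defn}

The twist turns an arbitrary function into an inner product of length $2k$, with no communication.
We then apply the standard masking protocol for inner products.

\begin{thm}\label{thm:PSM}{\bf [Theorem \ref{thmalpha:PSM}]}
Every $f:\bbF_2^k\times\bbF_2^k\to\bbF_2$ has a perfect entangled PSM protocol with two messages of $2k+1$ bits.
It uses $O(4^k)$ EPR pairs, and the referee's decoding map does not depend on $f$.
For some $f$, communication $\Omega(k)$ is necessary.
\end{thm}
\begin{proof}
Let $V=\bbF_2^k\times\bbF_2^k$ and $c(x,y):=f(x,y)+f(0,0)$.
Alice and Bob run the $c$-twist on $\big((x,0),(0,y)\big)$, obtaining $(w_1,w_2)$ and $(w_1',w_2')$, respectively.
Equation (\ref{eqn:Exchange}) reads
$$
x\cdot(w_1+w_1')+y\cdot(w_2+w_2')=f(x,y)+f(0,0).
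$$
Alice knows $g:=(x,w_2)$ and $\alpha:=x\cdot w_1+f(0,0)$, and Bob knows $g':=(w_1',y)$ and $\alpha':=y\cdot w_2'$.
In these terms,
\begin{equation}\label{eqn:InnerProduct}
f(x,y)=g\cdot g'+\alpha+\alpha'.
\end{equation}

From $4k+1$ further EPR pairs, the players obtain shared uniform $r,r'\in\bbF_2^{2k}$ and $b\in\bbF_2$.
Alice sends $(p,a)$ and Bob sends $(p',a')$, where
$$
p:=g+r,\qquad a:=\alpha+p\cdot r'+b,\qquad p':=g'+r',\qquad a':=\alpha'+r\cdot g'+b.
$$
The referee outputs
$$
p\cdot p'+a+a'=p\cdot g'+r\cdot g'+\alpha+\alpha'=g\cdot g'+\alpha+\alpha',
$$
which equals $f(x,y)$ by Equation (\ref{eqn:InnerProduct}).

For privacy, fix the inputs and the outcomes of the twist.
The map $(r,r',b)\mapsto(p,p',a)$ is a bijection, so $(p,p',a)$ is uniform.
The remaining bit is $a'=f(x,y)+p\cdot p'+a$.
Hence the distribution of the messages depends only on $f(x,y)$.

Finally, a PSM protocol gives an ordinary communication protocol by letting Bob act as the referee.
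The inner product function on $\bbF_2^k\times\bbF_2^k$ requires $\Omega(k)$ communication even with unlimited entanglement \cite{CDNT}.
\end{proof}

Since the referee need not know $f$, the same method gives an unconditional exponential separation.
In the {\bf generalized addressing problem} of Babai, G\'al, Kimmel and Lokam \cite{BGKL}, Alice sees a table $D:V\to\bbF_2$ and $x\in V$, while Bob sees $D$ and $y\in V$.
Each sends one message to a referee, who sees $x$ and $y$ and must output $D(x+y)$.
The lower bound below is the argument of \cite{BGKL} combined with Lemma \ref{lem:RAC}.

\begin{prop}\label{prop:Addressing}
If Alice and Bob are entangled, the addressing problem over $V=\bbF_2^m$ can be solved without error using $2m+1$ classical bits.
Without entanglement, every protocol with public coins, error at most $1/3$, and two messages of $\ell$ qubits has $\ell\geq2^{\lfloor m/2\rfloor}/36$.
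\end{prop}
\begin{proof}
The players run the $c$-twist on $(x,y)$ for $c=D+D(0)$ and send their outcomes, and Alice also sends $D(0)$.
The referee outputs $(x+y)\cdot(w+w')+D(0)=D(x+y)$.

For the lower bound, write $V=V_1\oplus V_2$ with both dimensions at most $\lceil m/2\rceil$.
Let $D$, $x\in V_1$ and $y\in V_2$ be uniform, and fix the public coins so that the average success probability is at least $2/3$.
For given $(D,x,y)$, the two messages are now in a product state.
Encode $D$ by the tensor product of Alice's messages for all $x\in V_1$ and Bob's messages for all $y\in V_2$.
This takes at most $2^{\lceil m/2\rceil+1}\ell$ qubits.
Every entry of $D$ can be guessed by running the referee on two of the factors, so the numbers $\beta_i$ of Lemma \ref{lem:RAC} have mean at least $1/3$.
Therefore $2^m/9\leq2^{\lceil m/2\rceil+2}\ell$.
\end{proof}

\bigskip

Two questions remain open.
The first is whether polylogarithmically many EPR pairs suffice for retrieval with polylogarithmic communication.
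If so, a quantum user could supply them along with the queries, and no prior entanglement would be needed.
The second is whether Lemma \ref{lem:Exchange} has an analogue for more than two parties, which would bear on retrieval from colluding servers and on multiparty PSM.

\end{document}
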